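\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\fbox{#1}\ }
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\theoremstyle{remark}
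\newtheorem{rem}[Teo]{Remark}

\begin{document}

\title[A counterexample to the Lawson--Osserman conjecture]{The prescribed vertical mean curvature system: sharp regularity in the plane and a counterexample to the Lawson--Osserman conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the plane, Lipschitz solutions to the prescribed vertical mean curvature system with right-hand side in $L^r$ solve the inner variation system for every $r\ge1$, and belong to $W^{2,r}_{\loc}$ for every $1<r<\infty$. In every dimension $m\ge3$ and codimension $n\ge2$ both conclusions fail, already for zero right-hand side. This disproves the Lawson--Osserman conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $u:B_1\subset\R^m\to\R^n$ be Lipschitz and let $g=\mathrm{Id}+Du^TDu$. We consider distributional solutions of the \emph{prescribed vertical mean curvature system}
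\begin{equation}\label{PMC}
\frac1{\sqrt{\det g}}\partial_i\big(\sqrt{\det g}\,g^{ij}\partial_ju^l\big)=f^l,\qquad l=1,\dots,n,
\end{equation}
with $f\in L^r(B_1,\R^n)$. If $u\in W^{2,1}_{\loc}$, the chain rule shows that $u$ also solves the inner variation system
\begin{equation}\label{Inner}
\frac1{\sqrt{\det g}}\partial_i\big(\sqrt{\det g}\,g^{ij}\big)=-f\cdot\partial_ju,\qquad j=1,\dots,m.
\end{equation}
Together, the two systems say that the graph of $u$ is a varifold with mean curvature in $L^r$, to which Allard's theory \cite{ALL} applies. H. B. Lawson and R. Osserman conjectured that, for $f=0$, \eqref{PMC} implies \eqref{Inner} for every Lipschitz map \cite[Conjecture 2.1]{LO}.

\medskip

The conjecture is true for $n=1$, where the area integrand is convex. J. Hirsch, C. Mooney and R. Tione proved it for $m=2$ in \cite{HMT1}. In \cite[Theorem 1.1]{HMT2} they showed that, for $m=2$ and $r>2$, Lipschitz solutions of \eqref{PMC} lie in $W^{2,r}_{\loc}$, and they asked what happens for $m\ge3$. There the conjecture is known under bounds on the $2$-dilation of $u$, by C.-J. Tsai and M.-T. Wang \cite{TW}; see also \cite{DIM} for the related question on viscosity solutions. Irregular critical points of other quasiconvex and polyconvex energies were constructed by S. M\"uller and V. \v Sver\'ak \cite{MS} and by L. Sz\'ekelyhidi \cite{SZ}, with integrands designed for the purpose. Our main result settles all the remaining cases of the conjecture.

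\begin{Teo}\label{thm:main}
Let $m\ge3$ and $n\ge2$. There is $u\in\Lip(B_1,\R^n)$ which solves \eqref{PMC} with $f=0$ and does not solve \eqref{Inner}. In particular $u\notin W^{2,1}_{\loc}$. The map $u$ is smooth on an open set of full measure and, if $m=3$, it agrees with a linear map on $\partial B_1$.
\end{Teo}

Thus the regularity theorem of \cite{HMT2} has no analogue in higher dimension. Neither does the compactness theorem \cite[Theorem 1.2]{HMT2}, see Remark \ref{rem:comp}. In the plane, on the other hand, the restriction $r>2$ can be removed.

\begin{Teo}\label{thm:plane}
Let $m=2$ and let $u$ be a Lipschitz solution of \eqref{PMC} with $f\in L^r(B_1,\R^n)$, $1\le r<\infty$. Then $u$ solves \eqref{Inner}. If $r>1$, then $u\in W^{2,r}_{\loc}(B_1,\R^n)$.
\end{Teo}

For $r=2$, compare the $W^{2,2}$ theory of Y. Bi and J. Zhou \cite{BZ}, which starts from a varifold and hence from both systems.

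\medskip

Let us outline the proof of Theorem \ref{thm:main}. We take $m=3$, $n=2$ and $u=(v,Hs)$ with $H$ large. To leading order, the equation for $v$ says that a current $J$ is divergence free on each level surface of $s$. We call $J\cdot\nabla v/|J|$ the slope of the current. Suppose that we are allowed to use one constant subsolution whose slope is less than $\lambda$. Laminating it with affine solutions, we reach a large set $U_\lambda$ of subsolutions of slope greater than $\lambda$. The main point is that we can rebuild the initial subsolution out of $U_\lambda$ and of \emph{curved} minimal graphs, which are steep along their boundary and have small gradient in most of their interior. These pieces are joined by thin tubes into a level surface of large genus, and we show that such a surface can be created from a plane and removed again as $s$ varies. Each round of this cycle solves the system on a fixed fraction of the domain and keeps the gradient bounded.

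The laminates and the final iteration are standard in convex integration, see \cite{MS,KIR}, but we use no $T_N$ configuration. The idea that three-dimensional geometry can achieve what laminates cannot is familiar from the conductivity example of M. Briane, G. Milton and V. Nesi \cite{BMN}.

\medskip

Section \ref{s:pre} contains the preliminaries. In Section \ref{s:main} we deduce Theorem \ref{thm:main} from two propositions. The first is proved in Section \ref{s:lam}, and the second in Sections \ref{s:surf}--\ref{s:ass}. Section \ref{s:plane} contains the proof of Theorem \ref{thm:plane} and is independent of the construction.

\section{Preliminaries and notation}\label{s:pre}

\subsection{The area functional}
Let $g(X)=\mathrm{Id}+X^TX$, $\A(X)=\sqrt{\det g(X)}$ and $B(X)=\A(X)g(X)^{-1}$. Then $D\A(X)=XB(X)$, and $D^2\A$ is positive on matrices of rank one. With $h=\sqrt{\det g}\,f$, systems \eqref{PMC} and \eqref{Inner} read
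\[
\dv D\A(Du)=h,\qquad \dv B(Du)=-Du^Th .
\]
Until Section \ref{s:plane} we take $m=3$, $n=2$, and we identify vector fields in $\R^3$ with $2$-forms.

\subsection{States and fields}
A \emph{state} is a couple $P=(X,Y)$ of $2\times3$ matrices such that $X$ has rank two and $YX^T$ is symmetric. A couple with $Y=D\A(X)$, of any rank, is called \emph{exact}.

A \emph{field} consists of a Lipschitz map $u$ and a bounded matrix field $\sigma$, both smooth on an open set of full measure, such that $\dv\sigma=0$ and $\sigma Du^T$ is symmetric. Its \emph{values} are the couples $(Du,\sigma)$. A field on a bounded domain has \emph{boundary value} $(X,Y)$ if its extension by $(Xx,Y)$ is a field on $\R^3$. All our domains have null boundary. By scaling and Vitali's covering theorem, such a field can be transferred to any other domain with the same boundary value and the same distribution of values.

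If $u$ and a symmetric $2\times2$ matrix $\Psi$ are Lipschitz, then the rows
\begin{equation}\label{pot}
\sigma^l=D\Psi^{l1}\times Du^2-D\Psi^{l2}\times Du^1
\end{equation}
are divergence free, and $\sigma^l\cdot Du^i=-(Du^1\times Du^2)\cdot D\Psi^{li}$ is symmetric. Conversely, a smooth field of rank two has such a \emph{potential} $\Psi$ locally. Indeed, in coordinates $(u^1,u^2,t)$ the last formula determines $\partial_t\Psi$. The two remaining equations can be solved on $\{t=0\}$ by a diagonal $\Psi$, and they propagate in $t$ because $\dv\sigma=0$. Approximating $(u,\Psi)$ by piecewise affine maps with the same boundary data, we obtain:
\begin{equation}\label{pw}
\parbox{0.85\textwidth}{on an open set where a field is smooth with values in an open set of states, it can be replaced by a field with piecewise constant values in the same set.}
\end{equation}

\begin{Def}
Fix an open set $\OO$ of states. A state is \emph{good} if all the states in a neighborhood of it are boundary values of uniformly bounded fields whose values are a.e.\ exact or in $\OO$.
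\end{Def}

Good states form an open set containing $\OO$. By \eqref{pw}, wherever a field takes values in a compact set of good states, it can be replaced by a field which is a.e.\ exact or in $\OO$, with a bound depending only on the compact set.

\begin{lemma}\label{lem:seg}
Let $P_0$ be good and let $P_1$ be good or exact. Suppose that $P_1-P_0=(a\otimes\xi,\dot Y)$ with $\xi\neq0$ and $\dot Y\xi=0$, and that $X$ has rank two on $[P_0,P_1]$. Then the interior points of this segment are good.
\end{lemma}

\begin{proof}
Note that $YX^T$ is affine along such segments. Let $P'=(X',Y')$ be a state near $(1-t)P_0+tP_1$. Move $\xi$ slightly, so that it is not in the span of the rows of $X'$. There is a nearby segment $[P_0',P_1']$ of the same kind with $P'=(1-t)P_0'+tP_1'$. If $P_1$ is exact, we find it by solving $D\A(X'+a'\otimes\xi)\xi=Y'\xi$ with the implicit function theorem. If $P_1$ is good, we use that symmetry is one nontrivial linear condition on $(a,\dot Y)$, depending continuously on $P'$ and $\xi$.

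Since $X^1\times\xi$ and $X^2\times\xi$ span $\xi^\perp$, this segment comes through \eqref{pot} from a segment of gradients $D(u,\Psi)$ with difference $A\otimes\xi$. Take $\xi=e_3$ and add to the linear map $(u,\Psi)$ representing $P'$ the function
\[
A\,\sgn(x_3)\min\{(1-t)|x_3|,\ 1-t|x_3|-\eps|(x_1,x_2)|\}
\]
on $\{t|x_3|+\eps|(x_1,x_2)|<1\}$. The values of the resulting field equal $P_1'$ or are $O(\eps)$-close to $P_0'$.
\end{proof}

\subsection{A steep second component}
For $H\ge1$ we write the rows of a state as
\[
X=(p,Hq),\qquad Y=(Hj,k),
\]
and call $(p,q,j,k)\in\R^{12}$ an \emph{$H$-state}. Symmetry means $j\cdot q=H^{-2}k\cdot p$. Exactness means $(j,k)=D\A_H(p,q)$, where
\[
\A_H(p,q)=\big(|q|^2+|p\times q|^2+H^{-2}(1+|p|^2)\big)^{1/2}.
\]
For $u=(v,Hs)$ and $(\Psi^{11},H\Psi^{12},\Psi^{22})=(\psi,\chi,\phi)$, formula \eqref{pot} becomes
\begin{equation}\label{potH}
j=d\psi\wedge ds-H^{-2}d\chi\wedge dv,\qquad k=d\chi\wedge ds-d\phi\wedge dv .
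\end{equation}

A \emph{limit state} is a point with $p\times q\ne0$ and $j\cdot q=0$. We write $a=k\cdot q$, and $p'$ for the part of $p$ orthogonal to $q$. The exact limit state $(j_0,k_0)=D\A_\infty(p,q)$ has
\[
j_0=\frac{|q|\,p'}{\sqrt{1+|p'|^2}},\qquad a_0=|q|\sqrt{1+|p'|^2}.
\]
Set $\hat\jmath=j-j_0$, $\hat\tau=\hat\jmath\cdot p$ and $\hat a=a-a_0$. For $\lambda>0$, let $U_\lambda$ be the set of limit states with
\begin{equation}\label{U}
\hat\tau>0,\qquad \frac{|\hat\jmath|^2}{\hat\tau}<\hat a-\hat\tau<\frac{\hat\tau}{\lambda^2}.
\end{equation}
This set is relatively open, and convex in $(j,k)$. The condition involves only $p',q,j,a$, and is unchanged if $q,j,a$ are multiplied by the same positive number.

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

Given an open ball $O\subset\R^{12}$, let $\OO_H$ be the set of states obtained from the $H$-states in $O$ by orthogonal changes of coordinates in $\R^3$ and $\R^2$. From now on goodness refers to $\OO_H$. We will use the condition
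\begin{equation}\label{seed}
0<j\cdot p<\lambda|j| .
\end{equation}

\begin{prop}\label{prop:A}
Suppose that $O$ contains a limit state satisfying \eqref{seed}. Then every point of $U_\lambda$ has a neighborhood in which, for all large $H$, every $H$-state is good.
\end{prop}

\begin{prop}\label{prop:B}
There are $\lambda>0$, a non-exact limit state $P_*$ satisfying \eqref{seed}, and a compact set $\mathcal C\subset\R^{12}$ with $\mathcal C\cap\{j\cdot q=0\}\subset U_\lambda$, with the following property. If $O$ is a small ball centered at $P_*$ and $H$ is large, there are $c,C>0$ such that every $H$-state in $O$ is the boundary value of a field bounded by $C$. This field is exact on a subdomain of relative measure at least $c$, and has values in $\mathcal C\cup O$ a.e.\ elsewhere.
\end{prop}

\step{Step 1: iteration.} Take $O$ as in Proposition \ref{prop:B}, so small that $\overline{\OO_H}$ contains no exact state for large $H$. By Proposition \ref{prop:A} and compactness, we can fix $H$ so that all $H$-states in $\mathcal C$ are good. Hence every state in $\OO_H$ is the boundary value of a field which is a.e.\ exact or in $\OO_H$, is exact on a fraction at least $c$ of the domain, and is bounded by a constant independent of the state.

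Start with a constant $(X,Y)\in\OO_H$ on $B_1$. At each stage, apply \eqref{pw} on the open set where the field is smooth with values in $\OO_H$, and insert these fields. The exact part is never changed, the measure of its complement decays geometrically, and all fields obey the same bound. In the limit we obtain a field $(u,D\A(Du))$ with boundary value $(X,Y)$. So $u$ solves \eqref{PMC} with $f=0$, equals $Xx$ on $\partial B_1$, and is smooth on an open set of full measure.

\step{Step 2: failure of \eqref{Inner}.} The mean of $D\A(Du)$ is $Y\ne D\A(X)$, so $u$ is not linear. If $\dv B(Du)=0$, then $\dv\big((Du-X)B(Du)\big)=0$. Testing with $u-Xx$ would give $Du=X$, since $B(Du)$ is positive definite. This proves the theorem for $m=3$, $n=2$. In general we add variables on which $u$ does not depend, and components equal to zero. \qed

\begin{rem}\label{rem:comp}
Filling $B_1$ with smaller and smaller copies of this field gives equi-Lipschitz solutions which converge uniformly to $Xx$, and whose gradients stay at a fixed distance from $X$ in $L^1$.
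\end{rem}

\section{Laminates}\label{s:lam}

Here we prove Proposition \ref{prop:A}. Let $G$ be the set of limit states for which its conclusion holds. It is relatively open, contains the limit states in $O$, and is invariant under $O(3)$. Rotating $\R^2$ by the angle $\gamma/H$ shows that it is also invariant under
\begin{equation}\label{gal}
(p,q,j,k)\mapsto(p+\gamma q,\,q,\,j,\,k-\gamma j),\qquad\gamma\in\R .
\end{equation}

\step{Step 1: segments.} Consider a segment of limit states with $P_0\in G$ and $P_1-P_0=(\dot p,\dot q,\dot\jmath,\dot k)$, where $\dot p,\dot q\parallel\xi$ and $\dot\jmath,\dot k\perp\xi$. Its interior lies in $G$ in each of these cases:
\begin{enumerate}[(i)]
\item $\xi\nparallel q$ and $P_1$ is exact;
\item $\xi\nparallel q$ and $P_1\in G$;
\item $\xi=q$, $\dot q=0$, $\dot\jmath\ne0$ and $P_1\in G$.
\end{enumerate}
By Lemma \ref{lem:seg}, it suffices to pass a nearby segment of $H$-states of the same kind through every $H$-state near an interior point. In case (i) we use the implicit function theorem. It applies because $\A_\infty=|(q,p\times q)|$ and the vectors $(q,p\times q)$, $(0,\xi\times q)$, $(\xi,p\times\xi)$ are independent, so that $D^2\A_\infty$ is positive on $\R^2\otimes\xi$. In the other cases we need a nearby direction with
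\[
\dot\jmath\cdot q+j\cdot\dot q=H^{-2}(\dot k\cdot p+k\cdot\dot p).
\]
It exists because the left-hand side takes both signs near the given direction: in (ii) we vary $\dot\jmath$ in $\xi^\perp$, and in (iii) we rotate $\xi,\dot p,\dot\jmath,\dot k$ together.

\step{Step 2: only $k\cdot q$ matters.} Let $(p,q,j,k)\in G$ and let $e\perp q$ be small and nonzero. By \eqref{gal}, the points
\[
\big(p\pm\gamma q,\ q,\ j\pm e,\ k\mp\gamma(j\pm e)\big)
\]
lie in $G$. By (iii) so does their midpoint $(p,q,j,k-\gamma e)$, for every $\gamma$. We may therefore describe $G$ in the variables $(p,q,j,a)$. In (i) and (ii) the condition on $\dot k$ can now be dropped, since it is met by changing the part of $k$ orthogonal to $q$ at $P_0$. In particular each fiber $G_{p,q}\subset q^\perp\times\R$ is convex, and if it is not empty its closure contains $(j_0,a_0)$.

\step{Step 3: large currents.} Suppose that $G$ contains a point with $j\cdot p=\mu|j|>0$. Write $e=j/|j|$ and $\mu=\tan\theta$. Average the point with its mirror image across the plane spanned by $e$ and $q$, and apply \eqref{gal}. We get a point of $G$ with $p=\mu e$, $q\perp e$ and $j\parallel e$.

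Any two points of this form with independent vectors $q$ are joined by a segment as in Step 1, with $\xi$ the difference of those vectors. The exact ones have $(j,a)=|q|(e\sin\theta,\sec\theta)$. Let $q_*,\nu\perp e$ be nonzero, with $\nu$ parallel to neither $q$ nor $q_*$. Average our point with each of the two exact points over $2q_*-q\pm2t\nu$, and then average the results. For large $t$ we obtain
\begin{equation}\label{large}
\big(\mu e,\ q_*,\ (t\sin\theta+O(1))e,\ t\sec\theta+O(1)\big)\in G .
\end{equation}

\step{Step 4: conclusion.} Let $\rho>\mu$. For large $t$ there is a unit vector $\xi\perp q_*$, with $\xi\cdot e=O(1/t)$, such that $j\cdot\xi$ is the same at \eqref{large} and at the exact point over $(\mu e+2\rho\xi,q_*)$. Take the point with $|p|=\rho$ on the segment joining them, rotate or reflect, and let $t\to\infty$. We find that, whenever $p\perp q$ and $|p|>\mu$, the fiber $G_{p,q}$ is not empty and has the recession directions $(e\sin\theta,\sec\theta)$ for both unit vectors $e\perp q$ with $e\cdot p=\mu$. Up to a factor, these directions are
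\begin{equation}\label{rec}
(j,1+|j|^2),\qquad j\cdot p=1,\quad|j|=1/\mu .
\end{equation}
Combining the two, we find points of $G_{p,q}$ at which $j$ is a positive multiple of $p$. So the hypothesis of Step 3 also holds for every larger $\mu$, and by \eqref{seed} it holds for all $\mu\ge\lambda$. For $|p|>\lambda$, the interior of the convex cone generated by \eqref{rec} with $\lambda\le\mu<|p|$ is the set of $(\hat\jmath,\hat a)$ in \eqref{U}; for $|p|\le\lambda$ that set is empty. Since $(j_0,a_0)\in\overline{G_{p,q}}$, this and \eqref{gal} give $U_\lambda\subset G$. \qed

\section{A periodic surface with small slope}\label{s:surf}

A \emph{pair} on an oriented surface consists of a locally Lipschitz function $v$ and a locally bounded closed $1$-form $\alpha$. We write $F=v+i\psi$, where $d\psi=\alpha$ locally. A pair may have some disjoint flat discs marked as \emph{cells}. Off the cells we require $F$ to be an orientation preserving local diffeomorphism, smooth up to the boundary of the cells, except at isolated \emph{saddles}, where $F=\mathrm{const}+z^2/|z|$ in an oriented chart. A point where $F=\mathrm{const}+z^2$ is turned into a saddle by a radial homeomorphism supported near it. We call this \emph{sharpening}.

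Given a metric, the \emph{current} $J$ is the divergence free vector field with $\alpha=\iota_J\mathrm{vol}$. Thus $dv\wedge\alpha=J\cdot\nabla v\,\mathrm{vol}$, and $J=\nabla v$ when $F$ is holomorphic. All strict inequalities for pairs are understood to hold uniformly.

A \emph{path} is a family of pairs which depends smoothly on a parameter $s$ once cells and saddles are held fixed by an isotopy. We allow finitely many exceptional values $s_0$, called \emph{tips}. Near a tip the pair is independent of $s$ outside some flat discs. In each of these it equals $|s-s_0|F^\pm(z/|s-s_0|)$ for $\pm(s-s_0)>0$, where the pairs $F^\pm$ agree outside a disc with the same $1$-homogeneous map.

In this section we work with the linearized inequality
\begin{equation}\label{lin}
(J-\nabla v)\cdot\nabla v>|J-\nabla v| .
\end{equation}
It is preserved if we add to $J$ a current $J'$ with $J'\cdot\nabla v\ge|J'|$. Given a lattice $\Gamma=\Z\gamma_1+\Z\gamma_2\subset\R^2$, we write $x=t_1\gamma_1+t_2\gamma_2$, $Q=\{|t_1|,|t_2|\le\frac25\}$ and $Q'=\{|t_1|,|t_2|\le\frac38\}$. A pair is periodic if $dv$ and $\alpha$ are. Its \emph{mean current} is the constant current on the plane with the same periods along $\Gamma$.

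\begin{prop}\label{prop:surf}
There are $\eps\in(0,1)$, $p\in\R^2$ and a lattice $\Gamma$, with $p\cdot\gamma_i\ge(1+\eps)|\gamma_i|$ and $p\cdot\gamma_1/p\cdot\gamma_2$ Diophantine, such that for all $\delta,\eta>0$ there is a periodic pair $F$ on a smooth connected periodic surface $M\subset\{|x_3|<\eta\}$ with these properties.
\begin{enumerate}[(a)]
\item Over the complement of $Q'+\Gamma$, $M$ is the plane $\{x_3=0\}$, $v=p\cdot x$, $J\cdot p\ge(1+\eps)|J|$ and $|p|^2\le\delta J\cdot p$.
\item $M$ divides $Q\times[-2\eta,2\eta]$ into two handlebodies.
\item The cells are horizontal, $J=\nabla v$ on them, and \eqref{lin} holds elsewhere.
\item The mean current satisfies $0<\bar J\cdot p<|\bar J|$.
\item A path, constant over the complement of $Q'+\Gamma$, joins $F$ to a pair $F_1$ without cells. Along it the cells shrink concentrically and disappear at a tip, $J=\nabla v$ on them, and $(J-\nabla v)\cdot\nabla v>0$ elsewhere.
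\end{enumerate}
\end{prop}

\begin{proof}
The construction is divided into steps.

\step{Step 1: a disc with $2N$ terminals.} For $F=A(r)\cos N\theta+iB(r)\sin N\theta$, with dots denoting derivatives in $\log r$,
\begin{equation}\label{polar}
r^2(J-\nabla v)\cdot\nabla v=\dot A(NB-\dot A)\cos^2N\theta+NA(\dot B-NA)\sin^2N\theta .
\end{equation}
Let $E$ be this map for $N=1$, with $(A,B)=(r,r)$ for $r\le1$ and $(r^{1/2},r^2)$ for $r\ge1$. Then \eqref{polar} is positive outside the unit disc. The set $\{|\im E|\le2\}$ contains $\{r\le\sqrt2\}$ and has two infinite fingers along the real axis. Cut them at $|\re E|=3$ and end each in a wedge. Continue $E$ there as a local diffeomorphism with $\im E=\pm2$ on the sides, so that near the vertex $\re E$ is affine in the distance from it and $\im E$ is affine in the angle. Call the resulting domain $\Delta$. Finally, compose $\re E$ with a function which is the identity on $[-2,2]$ and whose derivative lies in $(0,1]$ and is small outside $[-3,3]$. Then $(J-\nabla v)\cdot\nabla v\ge c(1+|J|)$ on $\Delta\cap\{r\ge1\}$.

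The domain $\Sigma=\{z:z^N\in\Delta\}$ has $2N$ equally spaced vertices $z_i$, with $|z_i|=1+O(1/N)$. Extend the function $z$ from the unit disc to a function $\tilde z=z+O(1/N)$ on $\Sigma$, interpolating at scale $1/N$. We require that $\im\tilde z$ be constant on each side, and that near each vertex $\re\tilde z$ be constant and $\im\tilde z$ affine in the angle. For $0\le t\le\frac12$ set
\begin{equation}\label{Ft}
F^t=\Big(\frac12+t\Big)\frac KN E(z^N)+t\tilde z .
\end{equation}
This is holomorphic on the unit disc. Outside it, the second term is a relative perturbation of size $O(1/K)$ of both $\nabla v$ and $J$, uniformly in $N$. We fix $K$ so large that \eqref{lin} holds there. The current leaving $\Sigma$ at $z_i$ is $c_i(t)=\pm(\frac12+t)4K/N+t\,O(1/N)$, with alternating signs, and we may assume that $|c_i(t)|$ increases with $t$.

Now let $t=\frac12$. We have $\sum c_i=0$ and $v(z_i)=\frac12\re z_i+O(1/N)$. In $\sum c_i\re z_i$ the alternating part cancels, and the rest tends to $\frac12\oint x_1dx_2=\frac\pi2$. Hence
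\[
\sum_i c_i\big(v(z_i)-\re z_i\big)\to-\frac\pi4\qquad\text{as }N\to\infty .
\]
We can therefore fix $N$, an integer $d\ge1$ and numbers $h_i\in\frac1d\Z$ such that
\begin{equation}\label{hi}
c_i\big(h_i-v(z_i)+\re z_i\big)>0\quad\text{for all }i,\qquad\sum_ic_ih_i<0 .
\end{equation}

\step{Step 2: a tube attached to a plane.} View $\C\setminus\{0\}$ as a plane with a tube, and sharpen $z+\log z$ at $-1$. For large $|z|$, let $b$ be a multivalued function, at bounded distance from $\arg z$, which is locally constant except across the half-strip $\{x_1>0,|x_2|<1\}$, where it increases by $2\pi$ as a function of $x_2$. With a cutoff $\chi$ at a large scale, replace the pair by
\[
z+\chi\log z+i(1-\chi)b .
\]
This is still a pair. Far away $v=x_1$, and $J$ is $e_1$ plus a nonnegative current along the half-strip.

Transfer it to a fixed smooth surface, a plane with a vertical round tube. Given $p$, rotate $e_1$ to $p/|p|$, and multiply $v$ by $|p|$ and $\alpha$ by $\Theta|p|$. There is $\Lambda\ge2$ such that \eqref{lin} holds whenever $|p|,\Theta\ge\Lambda$. This model can be scaled down at will. Any additional current can be led from the tube into the plane along a bundle of integral curves of $J$, preserving \eqref{lin}. Changing signs gives a model in which current enters the tube.

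\step{Step 3: the network.} Let $p=(1+\eps,\Lambda)$ and $y_i=(\ell\sgn c_i,h_i/\Lambda)$. Since $|y_i-z_i|=\ell-\sgn(c_i)\re z_i+O(1/\ell)$, by \eqref{hi} we can fix a large $\ell$ such that, for all $\eps\ge0$,
\begin{equation}\label{drop}
\sgn(c_i)\big(p\cdot y_i-v(z_i)\big)>|y_i-z_i| .
\end{equation}
Let $\gamma_1=(3\ell,\frac1{d\Lambda})$ and $\gamma_2=(0,W/\Lambda)$, with an integer $W$ so large that $\Sigma$ and the points $y_i$ lie well inside $Q'$. For $\eps\le1$ we have $p\cdot\gamma_i\ge(1+\eps)|\gamma_i|$.

The lines $\{\Lambda x_2\in\frac1d\Z\}$ project to a single closed curve in $\R^2/\Gamma$, which contains all the $y_i$. Since $\sum c_i=0$, this curve carries a positive piecewise constant current in the direction $e_1$ which jumps by $2c_i$ at $y_i$. Adding the segments from $0$ to $y_i$ with weights $2c_i$ gives a cycle. Its homology class is a vector $Z\in\R^2$, independent of $\eps$, with $\Lambda Z_2=2\sum c_ih_i<0$. We fix a small $\eps$, satisfying the Diophantine condition, such that
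\begin{equation}\label{gain}
Z\cdot p-Z_1=\eps Z_1+\Lambda Z_2<0 .
\end{equation}

\step{Step 4: the surface.} Fix $\Theta\ge\max\{\Lambda,1/\delta\}$ and then a large integer $n_0$. Place $n_0$ horizontal copies of $\Sigma$ at different heights in $(0,\eta/2)$. From each vertex $z_i$ of each copy draw a smooth curve which starts outward, descends strictly, and ends vertically on the plane near $y_i$, off the horizontal lines. We choose the curves disjoint from each other and from the copies. Using small heights, we make their lengths so close to $|y_i-z_i|$ that \eqref{drop} holds with the length on the right. Repeat periodically. Let $M$ be the smoothed boundary of the $\eta'$-neighborhood of these sets and of the lower half-space, with $\eta'$ very small.

Over $Q$, the lower side of $M$ consists of balls joined by $1$-handles. The upper side, swept from above, changes only at the height of a copy of $\Sigma$, where it gains $2N-1$ one-handles. This proves (b).

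We now define the pair.
\begin{itemize}
\item On both faces of each copy of $\Sigma$ we use the function $v$ and the current $J$ of $F^{1/2}$. The unit discs are the cells. At distance much larger than $\eta'$ from the vertices, the metric is arbitrarily close to that of the double of $\Sigma$. Across its edge only the normal derivative of $v$ jumps. We smooth this jump, which preserves \eqref{lin} since that inequality defines a convex set in $\nabla v$.
\item On the tubes $J$ is axial, with total current $2c_i$, and $v$ is a function of arclength. By \eqref{drop} it can increase along $J$ with slope greater than $1$. Since $|J|\sim1/\eta'$, \eqref{lin} holds. At both ends we interpolate over a length $O(\eta')$ with $v$ of large slope, which changes $v$ by $O(\eta')$ only.
\item On the plane we take $v=p\cdot x$ and $J=\Theta p$, and insert the model of Step 2 at the foot of each tube. We join the current of each tube to the corresponding horizontal line by a thin stream along a curve on which $v$ has slope greater than $1$; nearly horizontal curves will do. Along the lines we add $n_0$ times the current of Step 3, slightly thickened, with its jumps moved to the junctions. All streams avoid the other feet.
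\end{itemize}
This gives (a) and (c). The mean current is $\bar J=\Theta p+n_0Z/|\R^2/\Gamma|$. By \eqref{gain}, $\bar J\cdot p<\bar J_1\le|\bar J|$ for large $n_0$. Also $\bar J\cdot p>0$, because it is a multiple of $\int_{M/\Gamma}dv\wedge\alpha$. This proves (d).

\step{Step 5: removing the cells.} First decrease $t$ to $0$ in \eqref{Ft}. On the tubes, keep $v$ monotone and reduce the current to $2c_i(t)$. Send the current which no longer enters the tubes along the plane, from the junctions near $x_1=-\ell$ to those near $x_1=\ell$. Since $\ell$ is large, $v$ increases along these streams.

Near a cell, the pair now has the form used in \eqref{polar}. Put $b=B/A$. Then \eqref{polar} is positive if
\[
\max\{0,\,N/b-\dot b/b\}<\dot A/A<Nb ,
\]
and such an $A$ exists as soon as $\dot b>N(1-b^2)$. So $b$ may increase at any rate, and may decrease slowly where $b>1$. Keep the pair fixed near $r^N=\sqrt2$ and decrease the radius $\rho$ of the cell, with $b(\rho)=1$ and $F=A(\rho)(z/\rho)^N$ inside. Once $\rho$ is small, we can deform the profile until $A=cr$ and $b=b_0$ on an annulus, for any prescribed large $b_0$. On that annulus the pair is $1$-homogeneous, so its inner part can be scaled down to a point.

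On the other side of this tip we scale up a different filling of the same homogeneous map. Start from $z^N+\eps'\chi z$, where $\chi$ is a cutoff and $\eps'$ is small, and sharpen its simple critical points. Compose with a radial diffeomorphism equal to $z|z|^{1/N-1}$ for large $|z|$, and multiply the real and imaginary parts by $c$ and $cb_0$. For large $b_0$ this pair satisfies $(J-\nabla v)\cdot\nabla v>0$. This proves (e).
\end{proof}

\section{Creating and removing the surface}\label{s:dev}

\subsection{Admissible pairs}
Consider a pair on a surface in $\R^3$ with unit normal $\nu$, and let $\hat J=J-\nabla v/\sqrt{1+|\nabla v|^2}$. The pair is \emph{admissible} if $\hat J=0$ on the cells and $\hat J\cdot\nabla v>\lambda|\hat J|$ elsewhere. A $2$-form $\omega=a\,\mathrm{vol}$ is \emph{allowed} if $a=\sqrt{1+|\nabla v|^2}$ on the cells and $(\nabla v,\nu,J,a\nu)\in U_\lambda$ elsewhere. By \eqref{U}, for an admissible pair the allowed values of $a$ off the cells form a nonempty open interval.

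Off the cells, admissibility is preserved when the pair is multiplied by $R\ge1$. Indeed $\hat J$ becomes $R(\hat J+c\nabla v)$ with $c\ge0$, and $|\nabla v|>\lambda$.

Let $\eps$ be as in Proposition \ref{prop:surf}, $\lambda\le1$, $\tau=J\cdot\nabla v$ and $\beta=1+\lambda^{-2}(1+\eps/4)^{-2}$. We call the pair \emph{strong} where
\begin{equation}\label{strong}
\tau\ge(1+\eps/2)\lambda|J|,\qquad\min\{|\nabla v|,|\nabla v|^2\}\le2\delta\tau .
\end{equation}
In that case $|\nabla v|\ge\lambda$, so $j_0\cdot\nabla v$, $\lambda|j_0|$ and $\lambda^2a_0$ are $O(\delta\tau)$. We fix $\delta=\delta(\eps)$ so small that a strong pair is admissible and $\beta\,dv\wedge\alpha$ is allowed, together with its small relative perturbations. If $w$ is a local inverse of $F$, then
\begin{equation}\label{inv}
|J|/\tau=|\partial_vw|,\qquad|\nabla v|/\tau=|\partial_\psi w| .
\end{equation}
So on a compact set a large multiple of any pair without cells is strong.

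Apply Proposition \ref{prop:surf} with this $\delta$ and with $\eta$ small in terms of $\eps$ and $\Gamma$. Choose $R_1\ge1$ so that $R_1$ times the path in (e) satisfies \eqref{lin}. Note that $RF$ satisfies \eqref{lin} for $1\le R\le R_1$. Multiply all these pairs by a small $\lambda$. On each cell replace $v$ by the solution of the minimal surface equation with the same boundary values, and $\psi$ by its conjugate. Extend the change of $\psi$ to an annulus around the cell. The gradients change by $O(\lambda^3)$, uniformly up to the tip by scaling. We fix $\lambda$ so that all the resulting pairs are admissible.

From now on $F$, $F_1$, $p$ and $\bar J$ include the factor $\lambda$, and multiples of pairs with cells are understood with this correction. In particular
\begin{equation}\label{slope}
0<\bar J\cdot p<\lambda|\bar J|,\qquad|p|>\lambda .
\end{equation}

\subsection{Two lemmas}
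Let $\hat M$ be a connected oriented surface which, outside a compact set, is the exterior of a disc in $\C$. A pair on $\hat M$ is \emph{standard} if it is the identity outside a compact set. The first lemma is a variant of the theorem of Matveev and Sharko on the connectedness of spaces of Morse functions, see \cite{MAK}.

\begin{lemma}\label{lem:conn}
Any two standard pairs without cells are joined by a path of such pairs, constant outside a compact set and without tips.
\end{lemma}

\begin{proof}
Undo the sharpening. Each form $dv+i\alpha$ is then holomorphic for a smooth complex structure, standard at infinity. Join the two structures by a smooth path of such structures. For each $s$, let $v_s$ be the unique harmonic function with $v_s-\re z\to0$ at infinity, and let $\alpha_s=*dv_s$. Near infinity $F_s=z+O(1/z)$, so we can cut off the error at a large radius without creating critical points.

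It remains to make all critical points simple. Near a multiple one, add $c\chi z$ to $F_s$, where $z$ is a holomorphic chart depending smoothly on $s$, and the cutoff $\chi(z,s)$ depends only on $s$ near the critical points. Where $F_s''=0$, the map $(z,s)\mapsto F_s'(z)\in\C$ has rank at most one. By Sard's theorem, for a.e.\ small $c$ there are no multiple critical points where $\chi=1$. Finitely many such steps suffice. Then we sharpen.
\end{proof}

Next we turn a path into a field. Consider a path of standard pairs on $\hat M$, with forms $\omega$ which are as regular in $s$ as $dv\wedge\alpha$. Assume that:
\begin{enumerate}[(H1)]
\item The data are constant outside a compact set, and constant and without cells near the two ends of the path. The cells are concentric discs $\{|z|\le\rho(s)\}$ which begin and end at tips.
\item The integrals $\int\omega$ and $\int v\omega$ over a large compact set do not depend on $s$. Near a tip $\omega$ is self-similar, and in each disc these integrals equal those of the homogeneous pair.
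\item A bi-Lipschitz map, smooth on an open set of full measure, carries the surfaces (or a large compact part of them) to the level sets of a function $s$ in $\R^3$. Near each cell, $z$ is the horizontal coordinate and $s$ is affine in $x_3$. In the induced metrics, the pairs are admissible and the forms are allowed.
\end{enumerate}

\begin{lemma}\label{lem:flux}
For large $H$ there is a field with $u=(v_H,Hs)$ which is exact on the cells and has $v_H=v$ elsewhere. It has $(j,k)=(\alpha\wedge ds,\omega)$ near the two ends and outside a compact set. Off the cells, its values lie within $o(1)$ of a fixed compact subset of $U_\lambda$ as $H\to\infty$.
\end{lemma}

\begin{proof}
We first solve the system on the cells, and then extend the flux.

\step{Step 1: the cells.} Over a cell the graph of $u$ lies in a hyperplane. So $u$ solves the minimal surface system there if $v_H$ solves the scalar minimal surface equation in the variables $(z,s/e)$, where $e=(H^2+|Ds|^{-2})^{-1/2}$. Write $v_H=\rho\,\varphi(y,t)$, with $y=z/\rho$ and $dt=ds/\rho$. The cell becomes the cylinder $\{|y|\le1\}\times\R$, and
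\[
\rho\,\partial_z=\partial_y,\qquad\rho\,\partial_s=\partial_t-\rho'\,y\cdot\partial_y .
\]
The equation for $\varphi$ is polynomial in $e$, with coefficients bounded together with all their derivatives. For $e=0$ it is the minimal surface equation in $y$, which is solved by $\varphi_0=v/\rho$.

Solving linear Dirichlet problems on the disc, we find an approximate solution $\varphi_0+e\varphi_1+\dots$ with the boundary values of $\varphi_0$ and error $O(e^{10})$. In the variables $(y,t/e)$, the linearized operator is uniformly elliptic on the cylinder and its zeroth order coefficient is $O(e)$. By the maximum principle and Schauder estimates, its Dirichlet inverse $C^{3,1/2}\to C^{5,1/2}$ is bounded uniformly in $e$. The contraction principle gives a smooth exact solution within $O(e^{10})$. Hence $\varphi\to\varphi_0$ in $C^5$ with respect to $(y,t)$.

\step{Step 2: the flux.} Let $d$ denote the differential along the surfaces, and write
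\[
j=\alpha_H\wedge ds+H^{-2}\mathfrak m,\qquad k=\kappa\wedge ds+\omega_H .
\]
This defines a field precisely when
\begin{equation}\label{eqs}
\mathfrak m=\partial_sv_H\,\omega_H+dv_H\wedge\kappa,\qquad d\kappa=-\partial_s\omega_H,\qquad d\alpha_H=-H^{-2}\partial_s\mathfrak m .
\end{equation}
On the cells we use the exact flux. By Step 1, $\alpha_H\to\alpha$ and $\omega_H\to\omega$ there, and $\kappa$ is bounded, with derivatives. Off the cells we let $\omega_H=\omega+o(1)$. The correction is supported in an annulus around each cell, and is chosen so that $\int\omega_H=\int\omega$ and $\int v_H\omega_H=\int v\omega$.

Take a large compact subsurface with the cells removed. On it, the equation $d\kappa=\varrho$ with prescribed tangential boundary values is solvable when the data satisfy Stokes' theorem. We take $\kappa=*d\Phi$, where $\Phi$ solves a Neumann problem. The solution is linear in the data, bounded if $\varrho$ is bounded and the boundary values are $C^1$, and smooth where $\varrho$ is. We prescribe the exact values on the boundary of the cells and zero on the outer boundary.

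The second equation in \eqref{eqs} is solvable because $\int\omega_H$ is constant. Then
\[
\int\mathfrak m=\int\partial_sv_H\,\omega_H-v_H\,d\kappa=\frac d{ds}\int v_H\omega_H=0 ,
\]
so the third equation can be solved for $\alpha_H-\alpha$ in the same way. The forms $\kappa$ and $\partial_s\kappa$ are bounded uniformly in $H$, and hence $\alpha_H-\alpha\to0$.

Near a tip we solve only inside the shrinking discs, with the boundary values of the constant homogeneous pair. The compatibility conditions are in (H2). In the variables $z/|s-s_0|$ and $\log|s-s_0|$, after dividing $v,\alpha,\kappa$ by $|s-s_0|$ and $\omega,\mathfrak m$ by its square, the data are bounded with their derivatives in the parameter. So the estimates are uniform up to the tip. Different choices of $\kappa$, and then of $\alpha_H$, are patched by a partition of unity in $s$, since the equations contain no $s$-derivative of the unknown. Near the ends all corrections vanish.

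Off the cells we have $j=|Ds|J+o(1)$ and $k\cdot Ds=|Ds|a+o(1)$, with $k$ bounded. The last assertion follows from the remarks after \eqref{U}.
\end{proof}

On an interval where the path is constant, the subsurface in this proof can be any connected one containing the cells and their annuli.

\subsection{The construction}
Let $\vartheta$ be the continuous function equal to $i$ on $[i-\frac25,i+\frac25]$, $i\in\Z$, and affine in between. Set
\[
l(x)=t_2-\sqrt2\,t_1,\qquad\psi_1=\vartheta(t_2)-\sqrt2\,\vartheta(t_1),
\]
and let $J_1$ be the current of $dl$. The currents of $d\vartheta(t_2)$ and $-d\vartheta(t_1)$ vanish on $Q+\Gamma$ and are nonnegative multiples of $\gamma_1$ and $\gamma_2$. Adding any nonnegative multiples of them to $F$ keeps it strong outside $Q+\Gamma$.

\begin{prop}\label{prop:dev}
There are $I>1$, a bounded set $\mathcal R\supset Q$ with disjoint $\Gamma$-translates, and a Lipschitz potential $\Psi_\flat(x)=(\psi_\flat,0,\phi_\flat)$, the sum of a linear and a periodic function, with the following properties. Let $S\ge2$ and $s=Sx_3/2\eta$, and let $\mathcal F_\flat$ be the field \eqref{potH} with $v=p\cdot x$ and potential $\Psi_\flat$.
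\begin{enumerate}[(a)]
\item $\mathcal F_\flat$ takes values in a compact subset of $U_\lambda$, and its mean current is $\bar J+IJ_1$.
\item For large $H$, $\mathcal F_\flat$ can be modified in $\mathcal R\times\{|s|\le S\}$ so that it is exact on a subdomain of $Q\times\{|s|\le S\}$, and elsewhere has values within $o(1)$ of a compact subset of $U_\lambda$.
\item The field with $v=p\cdot x$ and potential $(\im F+I\psi_1)(1,0,\beta)$ agrees with $\mathcal F_\flat$ over the complement of $\mathcal R+\Gamma$, and with the modified field on $(\mathcal R\setminus Q)\times\{|s|\le S-1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We build the modification on an abstract surface, and use a large $I$ to fit it into the plane.

\step{Step 1: making room.} On each line $\{v=c\}$, the function $\im F+I\psi_1$ is strictly increasing outside $Q+\Gamma$. It also increases across each translate of $Q$, by the flux of $J$ through the corresponding level set in $M$. So $F+iI\psi_1$ maps the complement of $Q+\Gamma$ homeomorphically onto the complement of a lattice of translates of a Jordan domain $\Omega_0$, which does not depend on $I$. The lattice vectors are
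\[
\big(p\cdot\gamma,\ I\,l(\gamma)+O(|\gamma|)\big),\qquad\gamma\in\Gamma .
\]
The functions $p\cdot x$ and $l$ are independent, and $l\ne0$ on $\Gamma\setminus\{0\}$. Hence the shortest nonzero vector tends to infinity with $I$. Any given bounded part of $\C\setminus\Omega_0$ is thus, for large $I$, carried by the inverse map $w$ to a set with disjoint $\Gamma$-translates. By \eqref{inv},
\begin{equation}\label{w}
\lambda|\partial_vw|\le(1+\eps)^{-1},\qquad|\partial_\psi w|\le C/I .
\end{equation}
Let $M_Q$ be the part of $M$ over $Q$. Glue $\C\setminus\Omega_0$ along $F|_{\partial Q}$ to $M_Q$ and to $Q$. This gives surfaces $\hat M$ and $\hat M_\flat$, independent of $I$. The pairs $F$ and $F_1$ are standard on $\hat M$.

\step{Step 2: the flat pair.} Choose an allowed form $\beta\,dv\wedge\alpha+\omega'$ for $F$, with $\omega'$ supported over $Q'$. Let $\omega'_\flat$ be a smooth form supported in $Q'$ with the same integrals of $1$ and of $v$. On $Q$, take $v=p\cdot x$ and the current $\Theta'p$. For large $\Theta'$ this pair is strong and $\beta\,dv\wedge\alpha+\omega'_\flat$ is allowed. Extend it to a standard pair $F_\flat$ on $\hat M_\flat$ without changing $v$. This only requires extending $\psi$ so that it increases along each level line of $v$. By \eqref{w}, $F_\flat$ is strong everywhere if $I$ is large.

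\step{Step 3: creating handles.} In $Q'$ take two disjoint discs whose images under $F_\flat$ differ by a translation in $\psi$, and identify both with one disc $D$. In $\hat M_\flat\times[-1,1]$, replace the two cylinders over them by the double cover of $D\times[-1,1]$ branched along a U-shaped arc which ends vertically on the top face. This is possible because the cover is trivial over the bottom and lateral faces. We use charts in which the covering map is $z^2/|z|$ transversally to the arc.

The new manifold is the old one with a $1$-handle attached on top. Indeed, for the isotopic arc $\{s=v^2,\psi=0\}$ the cover is $\{s-v^2+i\psi=z^2\}$, on which $s=v^2+\re z^2$ has a single critical point, of index one. The functions $v,s$ and the form $\alpha$ lift, and $dv\wedge\alpha\wedge ds$ is bounded above and below. The forms $j=\alpha\wedge ds$ and $k=\beta\,dv\wedge\alpha$ are closed, with $j\cdot q=k\cdot p=0$. So they define a field for every $H$.

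Repeat this on as many couples of discs as the genus of $M_Q$. By Proposition \ref{prop:surf}(b), the part over $Q$ is diffeomorphic to the lower side of $M$ in $Q\times[-2\eta,2\eta]$. The bottom and lateral faces form a disc, so we can take the diffeomorphism to be the product one near the bottom face and over $Q\setminus Q'$. On the top we obtain a standard pair $F_-$ on $\hat M$ without cells. The upper side gives $F_+$ in the same way. By Lemma \ref{lem:conn}, both are joined to $F_1$ by paths.

\step{Step 4: the path.} All the pairs introduced so far are the identity outside a fixed disc $\{|z|\le R_0\}$. For such a pair, let $R*F$ equal $RF$ on the rest of the surface, and $\mu(|z|)z$ for $|z|\ge R_0$. Here $\mu$ decreases from $R$ to $1$, is eventually $1$, and $|z|\mu'/\mu$ is small in terms of $\eps,\delta,\lambda$. As $s$ runs over $[-S,-S+\frac12]$, we go through these stages, pausing between them:
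\begin{enumerate}
\item $R*F_\flat$, with $R$ increasing from $1$ to $R_2$;
\item the creation of handles, with $R_2*$ applied to it;
\item $R_2*$ applied to the path from $F_-$ to $F_1$;
\item $R*F_1$, with $R$ decreasing from $R_2$ to $R_1$;
\item $R_1*$ applied to the path from $F_1$ to $F$;
\item $R*F$, with $R$ decreasing from $R_1$ to $1$.
\end{enumerate}
We keep $F$ for $|s|\le S-\frac12$, and then go backwards, using $F_+$.

By \eqref{inv} and \eqref{w}, we can fix $R_2\ge R_1$, independently of $I$, so that stages (2) and (3) are strong. In the other stages the pairs are admissible over $Q$. They are strong outside $Q$ if $I$ is large, again by \eqref{w}.

Choose allowed forms $\beta\,dv\wedge\alpha+\omega'$ along the way, with $\omega'$ supported over $Q'$. We take $\omega'=0$ in stages (2) and (3), and use the forms of Step 2 for $F$ and $F_\flat$. It remains to arrange (H2). At a tip, we make a small relative change of $\omega$ on a large annulus in the rescaled variable. Globally, the integrals of $dv\wedge\alpha$ and $v\,dv\wedge\alpha$ are constant by Stokes' theorem. We make those of $\omega'$ and $v\omega'$ constant by adding $(c_0(s)+c_1(s)v)\chi\,dv\wedge\alpha$, where $\chi$ is a bump function on $\{R_3<|z|<2R_3\}$. For large $R_3$, independent of $I$ and $S$, this is a small relative change. In stage (2) it does not depend on $s$, so it can be added to $k$.

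Now fix $I$ so large that $w$ is defined on $\{|z|\le3R_3\}\setminus\Omega_0$, and let $\mathcal R$ be the union of its image with $Q$.

\step{Step 5: conclusion.} Outside $Q$ we place the surfaces on horizontal planes through $w$. Inside the box, stage (2) and its counterpart occupy the two handlebodies. Push these slightly away from $M$ and from the top and bottom faces. Put stage (1) on the horizontal planes so freed. Put the stages from (3) on, and the constant part, on surfaces parallel to $M$, with $s$ affine in the signed distance. We take them so close to $M$ that admissibility is unaffected.

Over $Q\setminus Q'$ the leaves are now horizontal, and $x_3$ is an increasing function of $s$. Across this collar we interpolate that function to $2\eta s/S$. This tilts the leaves by $O(\eta)$, which preserves \eqref{strong} by Proposition \ref{prop:surf}(a) and our choice of $\eta$.

Apply Lemma \ref{lem:flux} to the parts before, between and after the two handlebodies. For $|s|\le S-1$ we keep the corrections over $Q$. This proves (b) and (c), where $\mathcal F_\flat$ is given by $F_\flat$ and its form on each translate of $\mathcal R$. Its potential is $(\psi_\flat,0,\beta\psi_\flat+\phi_1)$, where $dv\wedge d\phi_1$ is the periodic extension of $\omega'_\flat$. By the Diophantine condition, Fourier series give a solution $\phi_1$ which is linear plus smooth periodic. This proves (a).
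\end{proof}

\section{Proof of Proposition \ref{prop:B}}\label{s:ass}

The current $Id\psi_1$ destroys the inequality \eqref{slope}, but it is needed only near the two ends of each modification. We place all the ends near two parallel planes, and remove that current in between.

Write $\Psi_\flat=\Psi_{\rm lin}+\Psi_{\rm per}$, $\mathbf e=(1,0,\beta)$ and $\zeta=l(x)+Sx_3/2\eta$. By convexity, the constant state $P_\flat$ with potential $\Psi_{\rm lin}$ lies in $U_\lambda$. Let $P_*$ be the constant state with potential
\[
\Psi_{\rm lin}-(I-\mu)\zeta\mathbf e .
\]
Its current is $\bar J+\mu J_1$. By \eqref{slope} we can fix $\mu\in(0,1)$ so that $P_*$ satisfies \eqref{seed}. It is not exact, since exact limit states have $j\cdot p=|p'||j|$ and $|p|>\lambda$.

Let $C_0=5+\sup_{\mathcal R}|l|$. Let $h$ be smooth and odd, with $0\le h'\le I$, $h'=I$ on $[0,S-C_0-1]$ and $h'=0$ on $[S-C_0,\infty)$. Put $S'=h(\infty)/(I-\mu)$. Then $S'-S\to\infty$ as $S\to\infty$. We fix $S$ with $S'\ge S+3C_1$, where $C_1$ is a large constant independent of $S$.

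Given a small $\eps'>0$ and a large $R$, choose radial cutoffs $\varphi_1,\varphi_2$ on $\R^2$ with gradients at most $\eps'$ and supports in $B_{R+C/\eps'}$. We require $\varphi_1=1$ on $B_R$, and $\varphi_2=1$ within distance $3C_1$ of $\spt\varphi_1$. Set
\[
L=\{|\zeta|<S'\varphi_2(x)\}.
\]

\step{Step 1: inserting the surfaces.} Start from $\mathcal F_\flat$. For each $\gamma\in\Gamma$ within distance $C_1/2$ of $\spt\varphi_1$, insert the modification of Proposition \ref{prop:dev}, translated to $x=\gamma$, $s=-l(\gamma)$. From now on $(v,Hs)$ is the resulting map, and we call the corresponding translates of $Q\times\{|s|\le S\}$ the boxes.

\step{Step 2: removing the extra current.} For $\gamma\in\Gamma$ let $g_\gamma(s)=\varphi_1(\gamma)h(s+l(\gamma))$, $y=v-p\cdot\gamma$, and
\[
\Psi_\gamma=\Big(g_\gamma+\frac{\beta}{2H^2}g_\gamma''y^2,\ -\beta g_\gamma'y,\ \beta g_\gamma\Big).
\]
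Substitution in \eqref{potH} shows that $\Psi_\gamma$ produces zero flux. Let $\chi_\gamma$ be the partition of unity made of products of piecewise affine functions of $t_1$ and $t_2$, with $\chi_\gamma=1$ on $Q+\gamma$. We subtract the flux of $\sum\chi_\gamma\Psi_\gamma$. Nothing changes over $Q+\Gamma$.

Elsewhere, the horizontal differential of $\sum\chi_\gamma g_\gamma$ is
\[
c_2\,d\vartheta(t_2)-\sqrt2\,c_1\,d\vartheta(t_1)+O(\eps'),\qquad0\le c_1,c_2\le I .
\]
By the choice of $C_0$ and $C_1$, the coefficients $c_i$ vanish except where the field is the one in Proposition \ref{prop:dev}(c). There we remove at most the currents contained in $Id\psi_1$, so the pair stays strong and $\omega=\beta\,dv\wedge\alpha$, up to errors $O(\eps'+H^{-2})$. All other terms change only the part of $k$ orthogonal to $q$, by a bounded amount.

\step{Step 3: the boundary value.} Let $\chi=1$ where $|\zeta|\le S+C_1$ and $x$ is within $C_1$ of $\spt\varphi_1$, and let $\chi$ be supported in $L$ with horizontal gradient $O(1/C_1)$. Subtract the flux of $(1-\chi)\Psi_{\rm per}$. Where $\chi\neq1$, the values of $J$ and $a$ are close to convex combinations of those of $\mathcal F_\flat$ and $P_\flat$, so we stay in $U_\lambda$ if $C_1$ is large.

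Next subtract the flux of $(I-\mu)(\zeta-\zeta')\mathbf e$, where $\zeta'$ is $\zeta$ truncated at $\pm S'\varphi_2$. Nothing changes in $L$. Outside $L$, the potential now differs from that of $P_*$ by
\[
\pm h(\infty)\Big(\varphi_2-\sum_\gamma\chi_\gamma\varphi_1(\gamma)\Big)\mathbf e .
\]
This is bounded, has gradient $O(\eps')$, and vanishes unless $R-C\le|x|\le R+C/\eps'$. We cut it off for large $|\zeta|$, over a length $1/\eps'$.

We have built a field with boundary value $P_*$ on the union of $L$ and a set of measure at most $C(\eps')R$. Outside $L$ its values are $O(\eps')$-close to $P_*$. In $L$, off the cells, they are within $O(\eps')+o(1)$ of a compact subset of $U_\lambda$ independent of $\eps'$, $R$ and $H$. We let $\mathcal C$ be a small closed neighborhood of that set. Both $L$ and the union of the cells have measure comparable to $R^2$. So for $R$ large in terms of $\eps'$ the cells fill a fixed fraction of the domain.

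\step{Step 4: nearby states.} Let $P$ be an $H$-state within distance $\rho$ of $P_*$. It is the pull-back, by a linear map $A=\mathrm{Id}+O(\rho)$, of an $H$-state $P'$ with the same $(p,q)$ as $P_*$. By \eqref{potH}, $P'-P_*$ has a linear potential with gradient $O(\rho)$, uniformly in $H$.

The boxes have a fixed size, and are at a fixed distance from each other and from $\partial L$. Using cutoffs around them, we modify this potential to be constant on each box, and add its flux. In the same way we modify $A$ to a diffeomorphism whose inverse is a translation on each box, and pull the field back. The cells remain exact, the values move by $O(\rho)$, and the boundary value becomes $P$. If the radius of $O$ is small, the values coming from $L$ are still exact or in $\mathcal C$. The others are $O(\eps')$-close to $P$, and hence lie in $O$ once $\eps'$ is small in terms of $P$. Neither the bound on the field nor the fraction filled by the cells depends on $\eps'$. \qed

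\section{Proof of Theorem \ref{thm:plane}}\label{s:plane}

Now $m=2$. We use three known results.
\begin{itemize}
\item Let $u_k$ be equi-Lipschitz and converge uniformly on a disc. If $\dv D\A(Du_k)=\dv F_k$, with $F_k$ bounded in $L^\infty$ and $F_k\to0$ in $L^1$, then $Du_k$ converges in $L^1$ \cite[Theorem 1.2]{HMT2}.
\item Lipschitz solutions with $f=0$ are smooth \cite{HMT1}.
\item Smooth entire solutions with $f=0$ and bounded gradient are affine \cite{CO}.
\end{itemize}
It suffices to work near the origin. Extend $h$ by zero and set $G=1+\mathcal Mh$, where $\mathcal M$ is the maximal operator. For $x\in B_{1/2}$ and $\rho<\frac14$ let
\[
E(x,\rho)=\Big(\fint_{B_\rho(x)}|Du-(Du)_{x,\rho}|^{3/2}\Big)^{2/3}.
\]

\step{Step 1: $E(x,\rho)$ is small when $\rho G(x)$ is small.} Otherwise, rescale at points and radii with $\rho_kG(x_k)\to0$. The rescaled maps $u_k$ are equi-Lipschitz on discs exhausting $\R^2$, and their right-hand sides tend to $0$ in $L^1_{\loc}$. On any disc, write $D\A(Du_k)=F_k+\nabla^\perp w_k$ with $F_k\to0$ in $L^1$. By Zhang's truncation lemma \cite{ZH}, we can replace $w_k$ by an equi-Lipschitz sequence, changing $Dw_k$ by $o(1)$ in $L^1_{\loc}$. Then $F_k$ is bounded. By the results above, a subsequence of $Du_k$ converges in $L^1_{\loc}$ to a constant, which is a contradiction.

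\step{Step 2: decay.} Let $U=Du-(Du)_{x,\rho}$, fix $t,\delta>0$, and let $\rho G(x)$ be small in terms of them. By Step 1 and the weak type estimate for $\mathcal M$, the sharp maximal function of $U$ in $B_\rho(x)$ is at most $\delta$ outside a set of relative measure $C_\delta\,\rho G(x)$. The Fefferman--Stein good-$\lambda$ inequality \cite[Chapter IV]{ST} bounds the relative measure of the rest of $\{|U|>t\}\cap B_{\rho/2}(x)$ by $C\delta t^{-5/2}E^{3/2}$. Since $U$ is bounded,
\[
\fint_{B_{\rho/2}(x)}|U|^3\le C\big(t^{3/2}+\delta t^{-5/2}\big)E(x,\rho)^{3/2}+C_\delta\,\rho G(x).
\]
Moreover $\dv\big(D^2\A((Du)_{x,\rho})U\big)=h+\dv O(|U|^2)$, and $L^1\subset W^{-1,3/2}$ locally. The $L^{3/2}$ theory for elliptic systems with constant coefficients gives
\[
E(x,\theta\rho)\le C\theta E(x,\rho)+C_\theta\Big(\fint_{B_{\rho/2}(x)}|U|^3\Big)^{2/3}+C_\theta\,\rho G(x).
\]
Choosing $\theta$, $t$, $\delta$ in this order, we get $E(x,\theta\rho)\le\theta^{3/4}E(x,\rho)+C(\rho G(x))^{2/3}$ whenever $\rho G(x)$ is small. By iteration $E(x,\rho)\le C(\rho G(x))^{2/3}$. As $Du$ is bounded, for $0\le\alpha\le\frac12$ and a.e.\ $x,y$,
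\begin{equation}\label{hol}
|Du(x)-Du(y)|\le C\big(|x-y|\,(G(x)+G(y))\big)^\alpha .
\end{equation}

\step{Step 3: inner variations.} We use the commutator argument of \cite{CET}. The mollifications $u_\eps$ solve
\[
\dv D\A(Du_\eps)=h_\eps+\dv R_\eps,\qquad R_\eps=D\A(Du_\eps)-(D\A(Du))_\eps ,
\]
and Taylor's formula gives
\begin{equation}\label{comm}
|R_\eps|+\eps|DR_\eps|+\eps^2|D^2u_\eps|^2\le C\fint_{B_\eps(x)}|Du-Du(x)|^2 .
\end{equation}
By \eqref{hol},
\[
\int|R_\eps||D^2u_\eps|\le\frac C\eps\int_{B_1}\min\{1,\eps G\}^{3/2}.
\]
This tends to $0$, because $t\,|\{G>t\}|\to0$ as $t\to\infty$ for $h\in L^1$. Passing to the limit in $\dv B(Du_\eps)=-Du_\eps^T(h_\eps+\dv R_\eps)$, we obtain \eqref{Inner}.

\step{Step 4: second derivatives.} Let $1<p<r$. By \eqref{hol} and \eqref{comm}, $f_\eps:=g_\eps^{ij}\partial_{ij}u_\eps$ satisfies $|f_\eps|\le C|\dv D\A(Du_\eps)|\le C\mathcal MG$, where $g_\eps=g(Du_\eps)$. The coefficients $g_\eps^{ij}$ satisfy \eqref{hol} with $\mathcal MG$ in place of $G$. We take $\alpha=\min\{\frac12,1-\frac1p\}$.

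For $x\in B_R$, $R<R'<\frac18$ and $t>0$, let $\rho=\min\{t/\mathcal M\mathcal MG(x),R'-R\}$. Freeze the coefficients at $x$, and represent $D^2u_\eps(x)$ by the fundamental solution with a cutoff on $B_\rho(x)$. This gives
\[
|D^2u_\eps(x)|\le\frac C\rho+C|f_\eps(x)|+CT^*f_\eps(x)+C\int_{B_\rho(x)}\frac{|g_\eps(y)-g_\eps(x)|}{|y-x|^2}|D^2u_\eps(y)|\,dy .
\]
Here $T^*$ is a maximal singular integral with smooth variable kernel, which is bounded on $L^r$ \cite{CZ}. By H\"older's inequality on dyadic annuli, the last term is at most $Ct^\alpha\mathcal M(1_{B_{R'}}|D^2u_\eps|^p)^{1/p}(x)$. For small $t$ we conclude that
\[
\|D^2u_\eps\|_{L^r(B_R)}\le\frac12\|D^2u_\eps\|_{L^r(B_{R'})}+C(1+\|h\|_r)+\frac C{R'-R}.
\]
The usual iteration over the radii bounds $D^2u_\eps$ in $L^r(B_{1/16})$ uniformly in $\eps$. \qed

\begin{thebibliography}{99}

\bibitem{ALL} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

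\bibitem{BZ} Y. Bi and J. Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, arXiv:2212.03043.

\bibitem{BMN} M. Briane, G. W. Milton and V. Nesi, \emph{Change of sign of the corrector's determinant for homogenization in three-dimensional conductivity}, Arch. Ration. Mech. Anal. 173 (2004), 133--150.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. 78 (1956), 289--309.

\bibitem{CO} S.-S. Chern and R. Osserman, \emph{Complete minimal surfaces in Euclidean $n$-space}, J. Analyse Math. 19 (1967), 15--34.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{DIM} B. Dimler, \emph{Regularity theorems for Lipschitz viscosity solutions to the minimal surface system}, arXiv:2610.15952.

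\bibitem{HMT1} J. Hirsch, C. Mooney and R. Tione, \emph{On the Lawson--Osserman conjecture}, Invent. Math. (2026), arXiv:2308.04997.

\bibitem{HMT2} J. Hirsch, C. Mooney and R. Tione, \emph{Regularity for the prescribed vertical mean curvature system in the plane}, arXiv:2610.01970. (We refer to its two main theorems as Theorems 1.1 and 1.2.)

\bibitem{KIR} B. Kirchheim, \emph{Rigidity and geometry of microstructures}, Lecture Notes 16, MPI MiS, Leipzig, 2003.

\bibitem{LO} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977), 1--17.

\bibitem{MAK} S. Maksymenko, \emph{Path-components of Morse mappings spaces of surfaces}, arXiv:math/9910085.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.

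\bibitem{ST} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\bibitem{SZ} L. Sz\'ekelyhidi, Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. 172 (2004), 133--152.

\bibitem{TW} C.-J. Tsai and M.-T. Wang, \emph{Calibrating forms for minimal graphs in arbitrary codimension}, arXiv:2604.04336.

\bibitem{ZH} K. Zhang, \emph{A construction of quasiconvex functions with linear growth at infinity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 19 (1992), 313--326.

\end{thebibliography}

\end{document}
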